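\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{main}{Main Theorem}
\renewcommand{\themain}{}

\newcommand{\proof}[1][]{\noindent{\it Proof{#1}: }}
\newcommand{\qed}{\hspace*{\fill}$\Box$\par\bigskip}
\newcommand{\PP}{{\mathbf P}^1}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}

\begin{document}

{\Large\bf\noindent
On the number of hyperelliptic families over a curve\par}
\vspace{8mm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\paragraph{Abstract.}
We show that a smooth complex curve of Euler number $-\chi<0$ carries at most
$C^{g\chi}$ non-isotrivial families of hyperelliptic curves of genus $g$, where
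$C$ is an absolute constant. Over the projective line with three or more
punctures there are at least $16^{g-o(g)}$, so the growth in the genus is
exponential.

The proof rests on a combinatorial restriction on the monodromy of points which
move holomorphically on the sphere without collision. It also shows that almost
no unramified covering of large degree of a hyperbolic affine curve is
monogenic.

\section*{introduction}

A theorem of Shafarevich type fixes a base and a class of algebraic objects,
and asserts that only finitely many non-isotrivial families of such objects
over this base are free of degenerate members. Each such theorem raises a
counting problem: how does the number of families grow with the size of the
objects?

In the classical case the objects are curves of genus $g\geq2$. The base $B$ is
a smooth connected complex algebraic curve, obtained from a projective curve of
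genus $q$ by removing $s$ points. We assume throughout that
$$\chi:=2q-2+s>0.$$
The subject began with the treatment of hyperelliptic curves by Shafarevich
\cite{sh}, and finiteness in general is due to Parshin \cite{pa} and Arakelov
\cite{ar}. Caporaso \cite{ca} showed that the number of families is bounded in
terms of $g,q,s$ alone. Heier \cite{he} made this explicit by means of Chow
varieties, with a bound which is far more than exponential in $g$.

Here we determine the order of growth in the hyperelliptic case. The branch
locus of a hyperelliptic family is a \emph{family of $n$ points} with $n=2g+2$.
By this we mean a pair $(P,D)$ of a $\PP$-bundle $P\to B$ and a divisor
$D\subset P$ which is finite and unramified of degree $n$ over $B$. It is
\emph{isotrivial} if all its fibres are projectively equivalent. Families are
always counted up to isomorphism over $B$.

\begin{main}
There is an absolute constant $C$ such that, for all $n\geq4$ and $g\geq2$,
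every base $B$ carries
\begin{enumerate}
\item at most $C^{n\chi}$ non-isotrivial families of $n$ points,
\item at most $C^{g\chi}$ non-isotrivial smooth projective families of
hyperelliptic curves of genus $g$.
\end{enumerate}
If $B$ is the complement of three or more points in $\PP$, these numbers are at
least $4^{n-o(n)}$ and $16^{g-o(g)}$ respectively.
\end{main}

Thus the number of non-isotrivial hyperelliptic curves of genus $g$ over
$\CC(t)$ with good reduction outside a fixed set of at least three places is
$e^{\Theta(g)}$. We make no attempt to optimise $C$, and we do not claim that
the dependence on $\chi$ is sharp.

\medskip
The first part of the theorem belongs to the theory of discriminant equations,
since a binary form whose discriminant is a unit on $B$ defines a family of
points. For $n=4$ this is essentially the unit equation, for which Evertse
\cite{ev} proved a bound exponential in $s$. J\"oricke \cite{jo} gave bounds for
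four points over bordered surfaces. For large $n$ the unit equation method of
Evertse and Gy\H{o}ry \cite{eg}, developed over number fields, gives
$e^{O(n^2)}$ classes of forms for each fixed algebra of rank $n$. Our bound,
over complex function fields, is exponential in $n$ and counts the forms
belonging to all algebras together.

The passage to all algebras is the main difficulty. An affine curve $B$ has at
least $(n!)^\chi/n$ connected unramified coverings of degree $n$, so an argument
which treats them one by one cannot give an exponential bound. Topology excludes
none of them: $\pi_1(B)$ is free, so the monodromy lifts to the braid group, and
every covering is the zero set of a monic polynomial with \emph{continuous}
coefficients, cf.\ Hansen \cite{ha}. We therefore have to ask:
\begin{quote}
How many coverings of $B$ are zero sets of monic polynomials with regular
coefficients?
\end{quote}
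Such coverings are called \emph{monogenic}. They turn out to be very rare.

\begin{thm}\label{cover}
There is an absolute constant $C$ such that at most $C^{n\chi}$ unramified
coverings of $B$ of degree $n$ embed over $B$ into a $\PP$-bundle. If $B$ is
affine, the proportion of monogenic coverings among the connected ones is at
most $n\,(C^n/n!)^\chi$.
\end{thm}

Our method is to number the points of a fibre in the order in which a
space-filling curve visits them, a device known from combinatorial optimisation
\cite{pb}. The Schwarz lemma, which also underlies the finiteness proof of
Imayoshi and Shiga \cite{is}, limits the change of cross-ratios along the base.
We show that the resulting change of numbering is a permutation whose matrix is
sparse at every scale. Such permutations are counted by the argument of Klazar
\cite{kl} which enters the proof of the Stanley--Wilf conjecture \cite{mt}. A
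further argument carries the count through the thin parts of $B$ and makes it
uniform in $B$.

\section*{families of points}

We write $B=\HH/\Gamma$, where $\HH$ is the hyperbolic plane of curvature $-1$.
The sphere $\PP$ gets the geodesic distance of the round sphere of radius $1$.

\begin{description}
\item[Definition:]
A \emph{configuration} is an injective map $z$ from a finite set of labels to
$\PP$. Its \emph{cross-ratio} at a quadruple $Q=(i,j,k,l)$ of distinct labels is
$$
[z_i,z_j;z_k,z_l]=\frac{(z_i-z_j)(z_k-z_l)}{(z_i-z_k)(z_j-z_l)}
\in\CC\setminus\{0,1\}.
$$
\item[Definition:]
Two configurations with the same labels are \emph{close} if their cross-ratios
at each quadruple have spherical distance at most $1/2$.
\end{description}

Since $2\arctan2-\pi/2>1/2$, a cross-ratio of modulus at most $1$ has modulus
at most $2$ in any close configuration.

Let $(P,D)$ be a family of $n$ points. The pull back of $D$ to $\HH$ consists
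of $n$ sections, which we label by $1,\dots,n$. They define for each
$\tau\in\HH$ a configuration $z(\tau)$, up to projective equivalence. Its
cross-ratios are holomorphic functions $\la_Q:\HH\to\CC\setminus\{0,1\}$. The
group $\Gamma$ permutes the sections through the \emph{monodromy}
$\rho:\Gamma\to S_n$, and
\begin{equation}\label{equi}
\la_{\rho(\gamma)Q}(\gamma\tau)=\la_Q(\tau).
\end{equation}
The $\la_Q$ are regular functions without zeros on the finite covering
$X=\HH/\ker\rho$ of $B$.

\begin{lemma}\label{schwarz}
There is an absolute constant $0<\e<1/2$ such that every holomorphic map
$\HH\to\CC\setminus\{0,1\}$ takes points at distance at most $\e$ to points at
spherical distance at most $1/4$.
\end{lemma}

\proof
The ratio of the spherical to the hyperbolic metric of $\CC\setminus\{0,1\}$
tends to zero at the punctures, so it is bounded. Now apply the Schwarz lemma.
\qed

We fix this $\e$. The \emph{thin part} of $B$ is the set of points on
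non-contractible loops of length less than $\e$. By the collar lemma it is the
disjoint union of $s$ cusps and at most $3q-3+s$ annuli. Each component of its
preimage in $\HH$ consists of the points moved less than $\e$ by some primitive
element of $\Gamma$.

For each puncture $p$ we choose a horodisc $\Theta_p$ above its cusp, a
generator $\gamma_p$ of the stabiliser, and a point $\tau_p\in\HH$ on its
boundary. Deep in $\Theta_p$ each $\la_Q$ is a Puiseux series in a local
coordinate $t$ at $p$. Let $v_p(\la_Q)$ be its order, normalised by $v_p(t)=1$.

\begin{lemma}\label{rigid}
A non-isotrivial family of points is determined by $\rho$ and the numbers
$v_p(\la_Q)$.
\end{lemma}

\proof
Let a second family, with cross-ratios $\la'_Q$, have the same data. By
(\ref{equi}) the functions $\la_Q$ and $\la'_Q$ have the same order at every
puncture of $X$, so $\la_Q=a\la'_Q$ with a constant $a$. Since
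$1-\la_{(i,j,k,l)}=\la_{(i,l,k,j)}$, also $1-\la_Q=b(1-\la'_Q)$ with a constant
$b$. If $\la_Q$ is not constant, this forces $a=b=1$.

Some cross-ratio is not constant, say that of the labels $1,2,3,4$. Over $X$ we
normalise both families so that the first three sections are $\infty,0,1$. Then
$z_4$ is a non-constant cross-ratio, so $z_4=z'_4$. For $j>4$ both $z_j$ and
$z_j/z_4$ are cross-ratios, and at least one is not constant, so $z_j=z'_j$.

Hence the two families are isomorphic over $X$ by a map which preserves labels.
This map is unique, and the monodromies agree, so it descends to $B$.
\qed

\section*{numberings of configurations}

Let $h:[0,1]\to[0,1]^2\subset\CC$ be the Hilbert curve. It is continuous,
carries length to area, and maps the $4^k$ intervals $[j4^{-k},(j+1)4^{-k}]$
onto the $4^k$ closed dyadic squares of side $2^{-k}$. If
$4^{-k-1}<|t-t'|\leq4^{-k}$, then $h(t)$ and $h(t')$ lie in two such squares
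which meet. Therefore
\begin{equation}\label{holder}
|h(t)-h(t')|\leq6\,|t-t'|^{1/2}.
\end{equation}
The \emph{parameter} of a point of the square is its smallest preimage.

\begin{description}
\item[Definition:]
Let $z$ be a configuration with $m$ labels. A bijection $r$ from the labels to
$\{1,\dots,m\}$ is an \emph{admissible numbering} if, in some projective
coordinate, all points of $z$ lie in $[0,1]^2$ and $r$ lists them by increasing
parameter. An \emph{interval} of $r$ is a non-empty set of labels with
consecutive numbers.
\end{description}

The numbering induced on a subset of the labels is again admissible. This
section is devoted to the following statement.

\begin{prop}\label{few}
There are an absolute constant $A$ and sets $\cP_m\subset S_m$, closed under
inversion and with $|\cP_m|\leq A^m$, such that $r'r^{-1}\in\cP_m$ whenever $r$
and $r'$ are admissible numberings of two close configurations with $m$ labels.
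\end{prop}

\begin{lemma}\label{pack}
Suppose that each of $N$ disjoint intervals of an admissible numbering contains
the labels of two distinct points $x_l,y_l$, and that
$|[x_k,x_l;y_k,y_l]|\leq2$ for all $k\neq l$. Then $N<8000$.
\end{lemma}

\proof
We work in a coordinate which defines the numbering, and assume that
$d=|x_1-y_1|$ is the smallest of the distances $|x_l-y_l|$. For $l>1$ let
$u\leq w$ be the two numbers $|x_1-x_l|$ and $|y_1-y_l|$. By hypothesis
$$uw\leq2d\,|x_l-y_l|\leq2d\,(2w+d).$$
If $w\geq d$ this gives $u\leq6d$, and otherwise $u<d$. So each pair has a point
within $7d$ of $x_1$.

By (\ref{holder}) the parameters of $x_l$ and $y_l$ differ by at least $d^2/36$.
Between them take the segment of length $d^2/36$ which starts at the parameter
of the point just found. These $N$ segments are disjoint, and $h$ maps them into
the disc of radius $8d$ about $x_1$. Comparing length and area we get
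$N\leq36\cdot64\pi<8000$.
\qed

\begin{lemma}\label{sparse}
Let $r,r'$ be admissible numberings of close configurations $z,z'$. Partition
the labels into $a$ intervals of $r$, and also into $b$ intervals of $r'$. Then
at most $10^6(a+b)$ pairs of intervals, one from each partition, intersect.
\end{lemma}

\proof
We identify labels with the points of $z$, in a coordinate in which these are
finite, and measure all diameters there. Charge each intersecting pair to a
member of smallest diameter. It suffices to show that an interval $E$ of either
partition is charged at most $10^6$ times.

Let $d$ be the diameter of $E$. If $d=0$, then $E$ meets only one interval of
the other partition. Otherwise let $F_1,F_2,\dots$ be the intervals of the other
partition which meet $E$ and have diameter at least $d$. Choose
$x_l\in E\cap F_l$ and $y_l\in F_l$ with $d_l:=|x_l-y_l|\geq d/2$.

Cover $E$ by $100$ squares of side $d/10$. If $x_k$ and $x_l$ lie in the same
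square, then
$$
|x_k-x_l|\leq\frac d6\leq\frac13\min(d_k,d_l),\qquad
|y_k-y_l|\leq d_k+d_l+\frac d6\leq3\max(d_k,d_l).
$$
So $|[x_k,x_l;y_k,y_l]|\leq1$, and the corresponding cross-ratio of $z'$ has
modulus at most $2$. Hence lemma \ref{pack} applies, whether the $F_l$ are
intervals of $r$ or of $r'$. Each square thus contains fewer than $8000$ of the
points $x_l$.
\qed

\proof[ of prop.\ \ref{few}]
Put $K=10^6$. Let $\cP_m$ consist of the permutations whose matrix has at most
$K(a+b)$ non-zero blocks whenever its rows are cut into $a$ and its columns into
$b$ intervals. This set is closed under inversion, and contains $r'r^{-1}$ by
lemma \ref{sparse}.

We count as in \cite{kl}. Let $k_0$ be minimal with $2^{k_0}\geq m$. At level
$k\leq k_0$ cut rows and columns into intervals of length $2^k$, the last one
possibly shorter. There are at most $2m2^{-k}$ intervals each way, hence at most
$4Km2^{-k}$ non-zero blocks. At level $k_0$ there is a single block. In passing
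from level $k$ to level $k-1$, each non-zero block offers at most $15$ choices
for the set of its non-zero subblocks. Level $0$ determines the permutation.
Summing over $k\geq1$ gives $|\cP_m|\leq15^{4Km}$.
\qed

\section*{transport along the base}

Next we follow admissible numberings along paths in $B$.

\begin{prop}\label{mono}
There is an absolute constant $A_2$ with the following property. For given $B$
and $n$ there is a list of at most $A_2^{n\chi}$ tuples $(\rho,(r_p)_p)$ such
that, for every family of $n$ points with suitably labelled sections, one of the
tuples consists of its monodromy and of admissible numberings $r_p$ of the
configurations $z(\tau_p)$.
\end{prop}

A path of length at most $\e$ is dealt with by prop.\ \ref{few}. A thin annulus,
however, may be arbitrarily long. To cross it we follow only one point from each
cycle of the local monodromy.

\begin{lemma}\label{chain}
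There is an absolute integer $c$ with the following property. Suppose that
$1\neq\gamma\in\Gamma$ moves both $\tau$ and $\tau'$ by at most $\e$, and that
$\rho(\gamma)^\ell$ fixes each label in a set $T$, where $\ell\geq1$. Then
$z(\tau)|_T$ and $z(\tau')|_T$ are joined by a chain of at most $c\ell$ steps
between close configurations.
\end{lemma}

\proof
Identify $\HH$ with a strip $0<\operatorname{Im}\zeta<H$, where
$0<H\leq\infty$, in such a way that $\gamma$ becomes $\zeta\mapsto\zeta\pm1$.
If $y$ denotes the euclidean distance to the boundary, the density of the
hyperbolic metric lies between $1/y$ and $2/y$. A point with $y<1$ is therefore
moved by at least $1/2$, so $\tau$ and $\tau'$ lie in the region $y\geq1$. By
(\ref{equi}) the cross-ratios of labels in $T$ are functions on the cylinder
$\HH/\ell\ZZ$. Put $M=2/\e$.

If $H<2M\ell$, then $\tau$ and $\tau'$ are joined in the cylinder by a path of
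hyperbolic length at most $2(2M+1)\ell$. We cut it into pieces of length at most
$\e$ and apply lemma \ref{schwarz}.

If $H\geq2M\ell$, vertical paths of hyperbolic length at most $2M\ell$ lead from
$\tau,\tau'$ to points $\zeta,\zeta'$ with $y\geq M\ell$. These paths are cut up
in the same way. It remains to show that $z(\zeta)|_T$ and $z(\zeta')|_T$ are
close, which we do by the classical argument for Picard's theorem.

Let $\la$ be a non-constant cross-ratio of labels in $T$. The horizontal circles
through $\zeta$ and $\zeta'$ have hyperbolic length at most $\e$. So $\la$ maps
them into the closed spherical discs $U,U'$ of radius $1/4$ about $\la(\zeta)$
and $\la(\zeta')$. We may assume that the circles are distinct. Let $Z$ be the
compact annulus between them. The set $W=\PP\setminus(U\cup U')$ is connected
and contains one of the omitted values $0,1,\infty$. Its subset $\la(Z)\cap W$
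is closed by compactness and open by the open mapping theorem, hence empty. As
$Z$ is connected, $U$ and $U'$ meet. So $\la(\zeta)$ and $\la(\zeta')$ have
distance at most $1/2$.
\qed

\begin{lemma}\label{thin}
There are an absolute constant $A_1$ and sets $\cQ_n\subset S_n$ with
$|\cQ_n|\leq A_1^n$ and the following property. If $1\neq\gamma\in\Gamma$ moves
both $\tau$ and $\tau'$ by at most $\e$, then $r'r^{-1}\in\cQ_n$ for every
family of $n$ points and all admissible numberings $r$ of $z(\tau)$ and $r'$ of
$z(\tau')$.
\end{lemma}

\proof
Put $\pi=r'r^{-1}$, $\s=r\rho(\gamma)r^{-1}$ and $\s'=\pi\s\pi^{-1}$. The
numbering $r\rho(\gamma)^{-1}$ is admissible for $z(\gamma\tau)$, which is close
to $z(\tau)$. Hence $\s\in\cP_n$, and in the same way $\s'\in\cP_n$. This leaves
at most $A^{2n}$ choices for the pair $\s,\s'$.

Let $T$ consist of the smallest element of each cycle of $\s$. There are at most
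$2^n$ choices for the set $\pi(T)$. Let $T_\ell\subset T$ be the subset coming
from cycles of length $\ell$, and $m_\ell$ its cardinality. The set
$\pi(T_\ell)$ is now known, since it consists of the elements of $\pi(T)$ in
cycles of $\s'$ of length $\ell$.

List $T_\ell$ and $\pi(T_\ell)$ in increasing order, so that $\pi|_{T_\ell}$
becomes an element of $S_{m_\ell}$. Apply lemma \ref{chain} to
$r^{-1}(T_\ell)$ and choose admissible numberings along the chain. By prop.\
\ref{few} this element is a product of at most $c\ell$ members of
$\cP_{m_\ell}$. Since $\cP_{m_\ell}$ contains the identity, there are at most
$A^{c\ell m_\ell}$ such products. As $\sum\ell m_\ell=n$, we have at most
$A^{cn}$ choices for $\pi|_T$.

Finally $\pi(\s^ix)=\s'^{\,i}\pi(x)$ determines $\pi$ from $\pi|_T$. None of
the sets of choices depends on the family or on $B$, so we may take
$A_1=2A^{c+2}$.
\qed

\proof[ of prop.\ \ref{mono}]
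We construct a graph mapping to $B$. Take a maximal $\e/10$-separated subset of
the thick part, and join any two of its points at distance at most $3\e/10$ by
the shortest geodesic. The injectivity radius at these points is at least $\e/2$
and the area of $B$ is $2\pi\chi$. So there are $O(\chi)$ vertices, each of
bounded valence, with absolute constants.

Add a vertex on each boundary circle of the thin part, taking the image of
$\tau_p$ for the cusp at $p$, and join it to a nearest old vertex. Finally join
the two new vertices of each thin annulus by an arc across that annulus. Every
path between vertices can be deformed into the union of the thick part and these
arcs, and then to an edge path. Hence the graph is connected, its fundamental
group maps onto $\pi_1(B)$, and it has $O(\chi)$ edges.

Given a family, choose an admissible numbering of the fibre of $D$ over each
vertex. Transport along an edge then gives a permutation. It lies in $\cP_n$ for
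the short edges, by lemma \ref{schwarz} and prop.\ \ref{few}, and in $\cQ_n$ for
the arcs, by lemma \ref{thin}. So there are $e^{O(n\chi)}$ possibilities for the
collection of these permutations.

Label the sections by the numbering at a fixed lift of one vertex. The
collection then determines the numbering at every lift of every vertex, and with
it $\rho$ and all $r_p$.
\qed

\section*{clusters at the punctures}

By lemma \ref{rigid} it remains to count the orders of the cross-ratios. Let
$n\geq4$.

\begin{prop}\label{orders}
There is an absolute constant $A_3$ such that the families belonging to one
tuple $(\rho,(r_p)_p)$ give rise to at most $A_3^{n\chi}$ different systems of
numbers $v_p(\la_Q)$.
\end{prop}

We use the language of clusters, cf.\ \cite{ddmm}. Given a family, choose a
coordinate on the generic fibre of $P$ in which no point of $D$ is at infinity.
Fix a puncture $p$ and put $\s=\rho(\gamma_p)$. Deep in $\Theta_p$ the sections
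are convergent Puiseux series $z_i$. The numbers $v_{ij}=v_p(z_i-z_j)$ are
invariant under $\s$, and
\begin{equation}\label{denom}
v_{ij}\in\tfrac1\ell\ZZ\quad\text{if $i\neq j$ are both fixed by $\s^\ell$.}
\end{equation}

\begin{description}
\item[Definition:]
A \emph{cluster} is a set of at least two labels of the form
$\{j\mid v_{ij}\geq a\}$, where $v_{ii}=\infty$. The \emph{depth} $d_I$ of a
cluster $I$ is the minimum of the $v_{ij}$ with $i,j\in I$. If $|I|<n$, its
\emph{length} is $\delta_I=d_I-d_{I'}>0$, where $I'$ is the smallest cluster
properly containing $I$. We call $I$ \emph{inner} if $|I|\leq n-2$.
\end{description}

Any two clusters are nested or disjoint, so there are fewer than $n$. Up to a
common constant, $v_{ij}$ is the sum of the lengths of the proper clusters
containing $i$ and $j$. In the expression
\begin{equation}\label{val}
v_p(\la_{(i,j,k,l)})=v_{ij}+v_{kl}-v_{ik}-v_{jl}
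\end{equation}
this constant cancels, and so does the contribution of a cluster with $n-1$
elements. Hence the inner clusters and their lengths determine all $v_p(\la_Q)$.

\begin{lemma}\label{shape}
Given $r_p$, there are at most $(64A_1)^n$ possibilities for the set of clusters
at $p$.
\end{lemma}

\proof
We claim that for some $\tau'\in\Theta_p$ the configuration $z(\tau')$ has an
admissible numbering $r'$ of which every cluster is an interval.

Let $\tau'$ tend to the cusp along a geodesic. By a similarity move the points
into $[0,\frac12]^2$. For a proper cluster $I$ let $a_I$ be its diameter and
$b_I$ its distance from the remaining points. Then $a_I/b_I\to0$. Choose an
integral power $w_I$ of $2$ with $b_I/4\leq w_I<b_I/2$, and translate all points
by a uniformly random vector in $[0,\frac12]^2$. The probability that $I$ does
not lie in the interior of a dyadic square of side $w_I$ is at most $2a_I/w_I$.

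So for $\tau'$ deep enough, some translation puts each proper cluster into the
interior of such a square. This square contains no other point of the
configuration, as its diameter is less than $b_I$. The labels whose parameters
lie in the corresponding subinterval of $[0,1]$ are then exactly those of $I$.
This proves the claim.

By lemma \ref{thin} there are at most $A_1^n$ choices for $r'$. A system of
fewer than $n$ intervals, any two nested or disjoint, is described by a word of
length at most $3n$ in dots and two kinds of brackets. There are at most
$4^{3n}$ such words.
\qed

\begin{lemma}\label{frac}
Given $\s$ and the set of clusters at $p$, there are at most $e^{4n}$
possibilities for the system of their depths modulo $\ZZ$.
\end{lemma}

\proof
Write $i\wedge j$ for the smallest cluster containing two distinct labels $i,j$.
Its depth is $v_{ij}$, and every cluster has this form. List the cycles
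$c_1,c_2,\dots$ of $\s$ so that their lengths satisfy
$\ell_1\leq\ell_2\leq\cdots$. Choose $x_a\in c_a$, and for $a>1$ choose
$y_a\in c_1\cup\dots\cup c_{a-1}$ such that $x_a\wedge y_a$ is as small as
possible. These choices need only the given data. We claim that every cluster is
carried by a power of $\s$ to one of
$$
x_a\wedge y_a,\qquad x_a\wedge\s^kx_a\quad(k\mid\ell_a,\ 0<k<\ell_a).
$$

Write the cluster as $I=i\wedge j$ with $i\in c_a$, $j\in c_b$, $b\leq a$, and
$a$ minimal. We may assume $i=x_a$. If $b<a$, then $x_a\wedge y_a\subset I$. A
proper inclusion would give $I=y_a\wedge j$, contrary to the minimality of $a$.
If $b=a$, then $j=\s^kx_a$ for some $k$. For any cluster $J$ containing $x_a$,
the integers $k$ with $\s^kx_a\in J$ form the stabiliser of $J$, a subgroup
containing $\ell_a\ZZ$. So $k$ may be replaced by $\gcd(k,\ell_a)$. This proves
the claim.

By (\ref{denom}) there are at most $\ell_a^2$ possible depths modulo $\ZZ$ for
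$x_a\wedge y_a$. There are at most $\ell_a$ for each $x_a\wedge\s^kx_a$, and
$\ell_a$ has at most $2\sqrt{\ell_a}$ divisors. The lemma follows from
$(2+2\sqrt\ell)\log\ell\leq4\ell$ and $\sum\ell_a=n$.
\qed

For the integral parts we need a known inequality. Let $f$ be a relatively
minimal semistable fibration of genus $g\geq1$ from a smooth projective surface
to a curve. Suppose that $f$ is smooth over an open subcurve of Euler number
$-\chi'<0$. The Arakelov inequality \cite{fa,de} says that
$\deg f_*\omega_f\leq g\chi'/2$. By Noether's formula the total number $N$ of
nodes in the fibres is $12\deg f_*\omega_f-\omega_f^2$. Since
$\omega_f^2\geq0$, we have
\begin{equation}\label{nodes}
N\leq6g\chi'.
\end{equation}

\begin{lemma}\label{total}
The sum $L$ of the lengths of all inner clusters at all punctures is at most
$18\,n\chi$.
\end{lemma}

\proof
Under a finite unramified base change both $L$ and $\chi$ are multiplied by the
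degree. So we may assume that $D$ consists of $n$ sections.

First let $n=2g+2$. Normalise three sections to $\infty,0,1$. The equation
$y^2=\prod(x-z_i)$, the product taken over the finite sections, defines a smooth
family of curves of genus $g$ over $B$. After a further unramified base change,
which makes the $3$-torsion of the Jacobian constant, it has semistable
reduction at all punctures.

This reduction is read off from the clusters, cf.\ \cite[\S4]{ch}, \cite{ddmm}.
The nodes of the stable reduction of the $n$-pointed line correspond to the
partitions $\{I,I^c\}$ given by inner clusters. The thickness $\delta$ of such a
node is $\delta_I$, or $\delta_I+\delta_{I^c}$ if $I^c$ is a cluster too. Above
it the double cover has one node of thickness $\delta/2$ if $|I|$ is odd, and
two nodes of thickness $\delta$ if $|I|$ is even. The sum of these thicknesses
is the number $N$ of nodes in the relatively minimal model. Hence
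$L\leq2N\leq6n\chi$ by (\ref{nodes}).

Now let $n\geq5$ be odd. If we delete the label $i$, the sum for the remaining
family is the sum of the $\delta_I$ over those $I$ for which both
$I\setminus\{i\}$ and $I^c\setminus\{i\}$ have at least two elements. An inner
cluster fails this condition for at most two values of $i$. So $L$ is at most
the total of the three sums for $i=1,2,3$.
\qed

\proof[ of prop.\ \ref{orders}]
By lemmas \ref{shape} and \ref{frac} there are at most $(64e^4A_1)^{ns}$
possibilities for the clusters at all punctures, together with their lengths
modulo $\ZZ$. The integral parts of the lengths of the inner clusters are at
most $ns$ non-negative integers with sum at most $18n\chi$, by lemma
\ref{total}. They can be chosen in at most $2^{ns+18n\chi}$ ways. Since
$s\leq\chi+2\leq3\chi$, the claim follows from (\ref{val}).
\qed

\section*{families of hyperelliptic curves}

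The lower bounds come from polynomials with two critical values, that is from
plane trees, cf.\ \cite{lz}.

\begin{lemma}\label{trees}
Let $B$ be a Zariski open subset of $\CC\setminus\{0,1\}$, with coordinate $t$,
and let $m\geq3$. There are at least
$$\frac1{m(m+1)}\binom{2m}m-2$$
polynomials $f\in\CC[x]$ of degree $m$ such that the divisors
$\{f(x)=t\}\cup\{x=\infty\}$ in $B\times\PP$ are pairwise non-isomorphic,
non-isotrivial families of $m+1$ points.
\end{lemma}

\proof
Consider the pairs $\alpha,\beta\in S_m$ which have $m+1$ cycles in total and
whose product is a fixed $m$-cycle $\kappa$. They correspond to rooted plane
trees with $m$ edges, so their number is $\frac1{m+1}\binom{2m}m$. Each pair
defines a covering of $\PP$ of genus $0$, unramified outside $0,1,\infty$ and
totally ramified over $\infty$. It is thus given by a polynomial $f$.

Two pairs give isomorphic coverings of $B$ only if they are conjugate under the
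centraliser of $\kappa$, which has order $m$. The covering is recovered from the
divisor as its component of degree $m$.

If the family is isotrivial, its cross-ratios are constant. Its monodromy is
then induced by a finite group of projective transformations fixing $\infty$.
Such a group is cyclic, so $\alpha$ and $\beta$ are powers of $\kappa$. A
non-trivial power has at most $m/2$ cycles, hence $\alpha=1$ or $\beta=1$. This
excludes only two pairs.
\qed

\proof[ of the main theorem]
By props.\ \ref{mono} and \ref{orders} and lemma \ref{rigid} there are at most
$(A_2A_3)^{n\chi}$ non-isotrivial families of $n$ points. This is the first
assertion.

The quotient of a smooth hyperelliptic family of genus $g$ by its involution is
a $\PP$-bundle $P$, and the branch divisor $D$ is unramified of degree $2g+2$
over $B$, cf.\ \cite{lk}. The pair $(P,D)$ depends only on the isomorphism class
of the family, and is isotrivial if and only if the family is. Suppose that two
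families give the same pair. The isomorphisms between their fibres over the
identity of $P$ form an unramified double covering of $B$, and the second family
is the twist of the first by this covering. There are at most $2^{\chi+2}$ such
coverings. So the number of non-isotrivial hyperelliptic families is at most
$$2^{\chi+2}(A_2A_3)^{(2g+2)\chi}\leq C^{g\chi}$$
for a suitable absolute constant $C$.

For the lower bounds we may assume that $0,1,\infty$ are punctures. Lemma
\ref{trees} with $m=n-1$ gives $4^{n-o(n)}$ families of points. For $m=2g+1$
these are the branch divisors of the smooth hyperelliptic families
$y^2=f(x)-t$, which are therefore non-isotrivial and pairwise non-isomorphic.
\qed

\section*{monogenic coverings}

Prop.\ \ref{mono} applies to isotrivial families as well, and so it also
answers the question of the introduction.\medskip

\proof[ of theorem \ref{cover}]
A covering of degree $n$ embedded in a $\PP$-bundle is a family of $n$ points.
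It is determined as a covering by its monodromy $\rho$. By prop.\ \ref{mono}
there are at most $A_2^{n\chi}$ such coverings, and the monogenic ones are among
them.

If $B$ is affine, $\Gamma$ is free of rank $\chi+1$. Mapping the first generator
to an $n$-cycle and the others arbitrarily gives $(n-1)!\,(n!)^\chi$ transitive
homomorphisms to $S_n$. They fall into at least $(n!)^\chi/n$ conjugacy classes,
which yields the stated proportion.
\qed

\end{document}
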